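\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{mainthm}[subsubsection]{Main Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{hyp}[subsubsection]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
\newcommand{\CY}{\mathcal Y}
\newcommand{\g}{\mathfrak g}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bU}{\mathbf U}
\newcommand{\be}{\mathbf e}
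\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\bs}{{\bar\sigma}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Meas}{Meas}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}

\title{$p$-adic $L$-functions for Panchishkin families on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper constructs $p$-adic standard $L$-functions for holomorphic cusp forms on unitary groups that are ordinary only for the parabolic subgroup attached to the signature. A single measure interpolates all weights and all local types on the Levi factor; for a definite group, the family is the whole of completed cohomology. Every prime with non-empty ordinary locus is allowed, nothing is assumed about the Hecke algebra, and both halves of the critical range are covered, with explicit factors at $p$ and at infinity. Part I contains the integrality statements and the zeta integral calculations. Part II contains the local theory of ordinary forms and the construction.
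\end{abstract}

\maketitle

\section{Introduction}

Eischen, Harris, Li and Skinner \cite{EHLS} attached $p$-adic standard $L$-functions to Hida families on unitary groups. This paper extends their main theorem to the much larger families cut out by Panchishkin's condition alone, and removes its auxiliary hypotheses.

\subsection{About the result}

According to Coates, Perrin-Riou and Panchishkin \cite{Co,CPR,Pa}, a critical motive should have a bounded $p$-adic $L$-function as soon as its local Galois representation at $p$ has \emph{one} subrepresentation accounting for the positive Hodge--Tate weights. Ordinarity, which asks for a full flag, is much more restrictive. Loeffler \cite{Lo} predicts that these $L$-functions vary over the entire space of deformations that preserve this one subrepresentation.

Let $G$ be a unitary group in $n$ variables for a CM field $\K$, with signatures $(a_\s,a_\bs)$. The automorphic form of Panchishkin's condition is ordinarity for the parabolic $P\subset G(\Q_p)$ with Levi factor $L=\prod_{w\mid p}\GL_{a_w}(\K_w)$. The corresponding family has expected dimension $\sum_\s a_\s(a_\s+1)/2$, against $\sum_\s a_\s$ for a Hida family. If $G$ is definite then $P=G(\Q_p)$ and there is no condition at all.

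Let $\pi$ be a $P$-ordinary holomorphic cuspidal representation of weight $\kappa$. The ordinary part of its normalized Jacquet module is an irreducible representation $\otimes_w\tau_w$ of $L$, which may be arbitrarily ramified. For a critical Hecke character $\chi$, the number to be interpolated is
\begin{equation}\label{Lvalue}
\CL(\pi,\chi)=\Omega^\chi\cdot E_\infty(\kappa,\chi)\cdot\prod_{w\mid p}\gamma\bigl(\tfrac{1-n}2,\tau_w\otimes\chi_w,\psi_w\bigr)^{-1}\cdot L^{Sp}\bigl(\tfrac{1-n}2,\pi\times\chi\bigr).
\end{equation}
Here $\Omega^\chi$ is a ratio of $p$-adic and complex CM periods, $E_\infty$ is the product of Gamma values \eqref{Einfty}, and $\gamma$ is the Godement--Jacquet factor. These local factors have the shape predicted in \cite{Co}.

Let $H$ be a maximal compact subgroup of $L$, and let $X$ be the Galois group of the maximal abelian extension of $\K$ unramified outside $S$ and $p$. Main Theorem \ref{main} provides an integral measure $\mu$ on $H\times X$, with values in $p$-adic cusp forms on $G\times G$, such that
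\begin{equation}\label{introformula}
\mu(F\otimes\hat\chi)=c\sum_\pi\CL(\pi,\chi)\,F^\sharp_\pi
\end{equation}
for every locally algebraic function $F$ on $H$ and every $\chi$ critical for the weight of $F$. The form $F^\sharp_\pi$ is the kernel of the operator defined by $F$ on the ordinary part of $\pi$. It carries the Petersson period and does not involve $\chi$. This improves on \cite[Main Theorem 9.2.2]{EHLS} in four ways.
\begin{enumerate}
\item Borel ordinarity is replaced by $P$-ordinarity, and the torus of weights by the non-commutative group $H$.
\item The Gorenstein, multiplicity one and minimality hypotheses are dropped, and we do not localize at a non-Eisenstein ideal.
\item The prime $p$ need not be unramified or split. We only ask that the ordinary locus be non-empty.
\item The critical values to the left of the center are interpolated as well.
\end{enumerate}

The theorem has three specializations. Each $P$-ordinary $\pi$ has a bounded $p$-adic $L$-function (Corollary \ref{single}). For definite $G$ there is one measure on $X$, with values in the endomorphisms of completed cohomology, that acts on every classical $\pi$ through the $p$-adic $L$-function of $\pi$ (Corollary \ref{definite}); the introduction to \cite{EHLS} notes that no construction was available in this setting. Finally, restriction to a torus gives an unconditional form of the theorem of \cite{EHLS} (Corollary \ref{hida}).

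\subsubsection{Clarifications}
We use unitary groups and not similitude groups. As in \cite{EHLS}, ``critical'' includes the requirement that the Hodge types be in the position dictated by the signature. Galois representations serve only as motivation.

\subsubsection{What this paper does not accomplish}
The strongest form of Loeffler's prediction asks for an element of the fraction ring of the big Hecke algebra itself. We obtain a Hecke-equivariant measure, and in the definite case an element of a saturation of that algebra. We do not prove that it descends to the algebra; see Remark \ref{descent}. The Euler factors at the bad primes $S$ are omitted, as in \cite{EHLS}. The constant $c$ is independent of weight, level and character, but we do not evaluate it.

\subsection{History}
The case $n=1$ is due to Katz \cite{Ka78}. For Hida families there are the constructions of Wan \cite{Wan} and of \cite{EHLS}; the archimedean factor of the latter was computed by Eischen and Liu \cite{EL}. Eischen and Wan \cite{EW} treat forms of finite slope on definite groups, and Jin \cite{Ji} treats individual forms on several classical groups. The closest work is Marcil's \cite{Ma1,Ma2,Ma3}. He considers parabolic ordinarity at split unramified primes, with the weight and type varying only by characters of the Levi factor. The $L$-function of \cite{Ma1} is conditional on conjectures in $P$-ordinary Hida theory, some of which are proved in \cite{Ma2}, and on further hypotheses. Over universal deformation spaces, $p$-adic $L$-functions were constructed for $\GL_2\times\GL_2$ in \cite{Lo,HL}.

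Several ingredients below are borrowed. Eisenstein measures in a matrix variable occur in \cite{Ei}. The Godement--Jacquet functional equation at $p$ is the key step of \cite{EHLS}. Prescribing a section by its Fourier coefficients, and letting the unwanted blocks tend to zero, follows Liu's treatment of symplectic groups \cite{Liu}; see also \cite{BS}. The archimedean integral is the one evaluated in \cite{EL}, and we recompute it in our normalization with the same tool, the Fock model. Section \ref{local} adapts arguments of Hida \cite{Hi} and Emerton \cite{Em}. Proposition \ref{irreducible} is proved in \cite{Ma3} for split $p$ and sufficiently large weight.

\subsection{Contents and structure of this paper}
Section \ref{forms} defines $p$-adic forms as functions on the isogeny class of an ordinary CM point. Section \ref{doubled} proves a $q$-expansion principle for them by restriction to a Hilbert modular variety; this is why no smooth model of a unitary Shimura variety is needed. Section \ref{zeta} computes Fourier coefficients and zeta integrals. The integral at $p$ is computed as an operator on the Jacquet module, so there are no test vectors to choose. Section \ref{local} proves that ordinary parts are irreducible, and gives a criterion for cuspidality. Section \ref{construction} states and proves the main theorem.

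\subsection{Notation and conventions}
Let $\K$ be a CM field with maximal totally real subfield $\K^+$, and let $p$ be any prime. We fix an isomorphism $\C\cong\C_p$ and identify the two fields. We write $\val$, $\|\cdot\|$ and $\CO$ for the $p$-adic valuation (with $\val p=1$), absolute value and valuation ring. The letter $\s$ runs over all embeddings $\K\to\C$. Each lies above a place $w\mid p$ of $\K$, and a subscript $\s$ denotes the $\s$-component of a complexified $\K$-module. Put $\be(x)=e^{2\pi ix}$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty=\be$, and $\psi_w=\psi_p\circ\tr_{\K_w/\Q_p}$. Averaging over a compact group $C$ is denoted $e_C$.

Let $V$ be a non-degenerate skew-hermitian space of dimension $n$ over $\K$, and let $G=U(V)$, viewed over $\Q$. Its Lie algebra $\g$ carries the pairing $(\beta,Z)=\frac12\tr_\Q(\beta Z)$. Let $J\in G(\R)$ be a complex structure on $V_\R$ polarized by the trace of the form; we may move $J$ in its conjugacy class. Put $\eps=-iJ\in\g_\C$, let $V_\C^\pm$ be its $\pm1$-eigenspaces, and let $a_\s=\dim V^+_\s$. Thus $a_\s+a_\bs=n$. Our only assumption is the following.

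\begin{hyp}[Ordinary hypothesis]\label{ordhyp}
The integer $a_\s=a_w$ depends only on the place $w$ below $\s$, and $V$ is hyperbolic at every place of $\K^+$ above $p$ that does not split in $\K$.
\end{hyp}

This says that $V\otimes\Q_p$ has a $\K$-stable Lagrangian with multiplicities $a_\s$. It is therefore necessary for the existence of ordinary points, and Lemma \ref{basepoint} shows that it is sufficient.

Fix a tame level $K^p=\prod_vK_v$ and a finite set $S$ of places of $\K^+$ prime to $p\infty$, such that $\K/\K^+$ is unramified and $K_v$ is hyperspecial at all other $v\nmid p\infty$. Each $K_v$ has volume $1$. Hecke characters $\chi$ of $\K$ are algebraic and unramified outside $S$ and $p$. We write $\chi_\infty(x)=\prod_\s\s(x)^{\ell_\s}$, and $\chi^\alg$ for the same expression on $(\K\otimes\C)^\times$. The sum $\ell_\s+\ell_\bs$ is independent of $\s$. The character $\hat\chi(x)=\chi(x)\chi^\alg(x_p)$ of the finite id\`eles is a continuous character of $X$.

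A \emph{constant} is a non-zero complex number that does not depend on weights, levels, characters or test functions.

\part*{Part I: $p$-adic forms and zeta integrals}

\section{Modular forms and $p$-adic modular forms}\label{forms}

\subsection{Base points}

\begin{lem}\label{basepoint}
One can choose $J$ and a CM algebra $Y\subset\End_\K V$ of degree $n$ over $\K$, on which the adjoint involution is complex conjugation, so that $J\in Y\otimes\R$ and $\eps\in Y\otimes\Q_p$.
\end{lem}

\begin{proof}
The last condition says that membership in the CM type defined by $J$ depends only on the $p$-adic place of $Y$. Suppose that all places above $p$ split. By real approximation, $V$ has an orthogonal basis for which the signature of each line at $\s$ depends only on $w$. Take $Y=\K^n$.

Otherwise $n$ is even. By weak approximation, $V$ is an orthogonal sum of planes satisfying Hypothesis \ref{ordhyp}, so we may assume $n=2$. Then $SU(V)$ spans a quaternion algebra $\mathcal D$ over $\K^+$, which is split above $p$ and at the indefinite real places. Embed in $\mathcal D$ a CM quadratic extension $\K'/\K^+$ split above $p$, and choose a CM type of $\K'$ that depends only on $p$-adic places. At each indefinite real place, exactly one of the two square roots of $-1$ in the completion of $\K'$ is polarized. Conjugating the embedding by an element of $\mathcal D^\times$ with negative reduced norm at that place exchanges the two. We can thus arrange that they define the chosen type at all indefinite places. At the definite places $J$ is a scalar. Since $a_\s$ depends only on $w$, the algebra $Y=\K\otimes_{\K^+}\K'$ works.
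\end{proof}

Fix such a choice. Then $V\otimes\Q_p=V^+\oplus V^-$, compatibly with the decomposition of $V_\C$. Let $P=LN$ and $P^-=LN^-$ be the stabilizers of $V^+$ and $V^-$. These letters denote $\Q_p$-points unless a field is indicated, and $\bar x\in L$ is the projection of $x\in P$. We identify
\[L=\GL_{\K\otimes\Q_p}(V^+)=\prod_{w\mid p}\GL_{a_w}(\K_w).\]
For $m\in L$, $\det m$ is the determinant on $V^+$; the determinant on $V$ is written $\det_V$. The modulus character is $\delta_P(m)=\prod_w|\det m_w|_w^{a_{\bar w}}$. The centralizer $K_\infty$ of $J$ is a compact form of $L(\C)$.

Choose an $\CO_\K$-lattice $\Lambda\subset V$ such that $\Lambda\otimes\Z_p=\Lambda^+\oplus\Lambda^-$, with $\Lambda^\pm\subset V^\pm$ dual for the trace form. Let $H$, $N_0$, $N_0^-$ be its stabilizers in $L$, $N$, $N^-$. The groups $N^\pm$ are vector groups, and we put $N_r=p^{-r}N_0$ and $N^-_r=p^{-r}N_0^-$. Let $t\in L$ act on $V^+$ by $p$, so that $t^{-1}N_rt=N_{r+2}$.

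The abelian variety $A=(V_\R,J)/\Lambda$ has CM by $Y$. It has good ordinary reduction over $\CO$, and $\Lambda^+$ is the Tate module of its formal group $\hat A$. The roots of unity $\be(p^{-r})$ therefore give an isomorphism $\Lambda^+\otimes\hat{\mathbb G}_m\cong\hat A$. Identify $\Lie\mathbb G_m$ with $\C$ by means of $\be$. The derivative of this isomorphism is then a $Y$-linear automorphism
\[\Omega\in L(\C)\]
of $V^+_\C=\Lie A$, independent of $\Lambda$. Its eigenvalues are the ratios $2\pi i\,\Omega_p/\Omega_\infty$ of Katz's periods. Put $\Omega^\chi=\chi^\alg(\det_V\Omega)$.

\subsection{Nearly holomorphic forms}\label{nearly}
A weight is a tuple $\kappa=(\kappa_{\s,1}\ge\dots\ge\kappa_{\s,a_\s})_\s$ of integers. Let $R_\kappa$ be the representation of $L(\C)=\prod_\s\GL(V_\s^+)$ with this highest weight. Write $|\kappa|$ for the sum of all entries and $\kappa_\s^{\min}=\kappa_{\s,a_\s}$. We call $\kappa$ \emph{discrete} if
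\begin{equation}\label{discrete}
\kappa_\s^{\min}+\kappa_\bs^{\min}\ge n\quad\text{whenever }a_\s a_\bs\ne0.
\end{equation}
These are the lowest $K_\infty$-types of the holomorphic discrete series.

An automorphic form $\varphi$ on $G(\A)$ is \emph{holomorphic} if it is killed by $\Lie N^-(\C)$, and \emph{nearly holomorphic} if it is killed by a power of that Lie algebra. It has weight $\kappa$ if it is $R_\kappa$-isotypic. Sums of forms of different weights are allowed. Forms of given level, weights and degree of near holomorphy make up a finite-dimensional space.

On nearly holomorphic forms, right translation integrates to an algebraic action $\varrho$ of $P^-(\C)$. The rule $\varphi(g_\infty q,g_f)=(\varrho(q)\varphi)(g_\infty g_f)$ extends $\varphi$ to a holomorphic function on the open subset $G(\R)P^-(\C)$ of $G(\C)$, on which $\g_\C$ acts by holomorphic derivatives. This is the description of $\varphi$ as a function of de Rham frames; compare \cite{GHH}.

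\subsection{$p$-adic avatars}
Let $\CY=G(\A_f^p)\times P$. For $\varphi$ nearly holomorphic and $x,y\in\CY$, put
\[\hat\varphi(y)=\varphi(\Omega\bar y_p,y),\qquad x*\varphi=\varrho(\bar x_p)\varphi(\,\cdot\,x),\qquad\|\varphi\|=\sup_{y}\|\hat\varphi(y)\|.\]
Then $\widehat{x*\varphi}(y)=\hat\varphi(yx)$. The map $\varphi\mapsto\hat\varphi$ is injective, because $G(\Q)$ is dense in $G(\R)\times G(\Q_p)$.

\begin{prop}\label{ST}
If $\varphi$ is holomorphic, then $\|\varphi\|<\infty$, and $\|e_{N'}\varphi\|\le\|\varphi\|$ for every compact open subgroup $N'\subset N$.
\end{prop}

\begin{proof}
A point $y\in\CY$ determines an abelian variety $A_y$, isogenous to $A$, with Tate module $y(\Lambda\otimes\hat\Z)$. It has good ordinary reduction and a polarization of degree prime to $p$, and $y_p$ trivializes its formal group. By the definition of $\Omega$, the number $\hat\varphi(y)$ is the value of $\varphi$ at $A_y$ in the resulting basis of $\Lie A_y$.

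At a neat level fixing $\varphi$, the locally symmetric space of $G$ is a union of components of a PEL moduli variety, which is finite over a Siegel moduli variety. Normalize in it the Siegel moduli scheme of prime-to-$p$ level. This gives a model of finite type over a $p$-adic integer ring, and every $A_y$ is an $\CO$-point of it. Now $\varphi$ is a linear combination of coordinates of sections, over the generic fiber, of tensor constructions in the Lie algebra of the universal abelian scheme. A power of $p$ makes these sections integral. Our bases are integral up to the fixed factor $2\pi i$, so $\|\varphi\|<\infty$.

For the second claim, after translating $\varphi$ it suffices to bound $\widehat{e_{N'}\varphi}(1)$. Replace $\Lambda\otimes\Z_p$ by its image under a power of $t$, so that its stabilizer $N''$ in $N$ fixes $\varphi$ and lies in $N'$. By Serre--Tate theory \cite[Theorem 2.1]{Ka81}, the deformation space of the special fiber of $A$ is $\Hom(\Lambda^-,\Lambda^+)\otimes\hat{\mathbb G}_m$. Its origin is $A$, since $\eps$ splits $A[p^\infty]$. The $\K$-action and the polarization extend over the subtorus $\mathcal T=N''\otimes\hat{\mathbb G}_m$. The geometric monodromy of the Tate module over the generic fiber of $\mathcal T$ respects them and is trivial on the graded pieces $\Lambda^\pm$, so it lies in $N''$. Hence $\varphi$, read in the canonical basis, pulls back to a power series $\varphi_{\mathcal T}$. It is a finite $\C$-linear combination of series over a discrete valuation ring.

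For $u\in N$, the quasi-isogeny between $A$ and $A_u$ is an isomorphism on connected and \'etale parts, hence on special fibers. From the Tate module of $A_u$ one reads off that its parameter is, up to a fixed sign, the class of $u$ in $N/N''=\mathcal T[p^\infty]$. So the values of $\varphi_{\mathcal T}$ at torsion points are the numbers $\hat\varphi(u)$. The supremum of their absolute values is the Gauss norm of $\varphi_{\mathcal T}$, which is the norm of the associated measure on the character lattice of $\mathcal T$. The average of $\varphi_{\mathcal T}$ over $N'/N''$ is the measure of an open subgroup, so it is at most $\|\varphi\|$.
\end{proof}

The relation between $N$ and the Serre--Tate torus is developed much further in \cite{Ho,GHH}.

\begin{rmk}\label{igusa}
In the setting of \cite{EHLS}, $\|\cdot\|$ is the usual norm on the Igusa tower. That tower is smooth, and over the components considered here every component of its special fiber meets $\CY$. Indeed, the ordinary locus is dense \cite{We}, connected components have irreducible special fibers \cite{Lan}, and $H$ is transitive on the fibers of the tower. So a form is integral on the tower exactly when its Serre--Tate expansions at the points of $\CY$ are integral. By the proof above, this means $\|\varphi\|\le1$.
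\end{rmk}

\subsection{Ordinary forms}\label{ordforms}
We use the following facts about an admissible representation $\Pi$ of $G(\Q_p)$ \cite[\S4]{Cas}; Jacquet modules are unnormalized. Let $C=C^+C_LC^-$ be an open compact subgroup with an Iwahori factorization. The part of $\Pi^C$ on which $e_C\Pi(t)$ is invertible maps isomorphically onto $(\Pi_N)^{C_L}$. There is a perfect $L$-invariant pairing of $\Pi_N$ with $(\Pi^\vee)_{N^-}$, and it agrees with the pairing of $\Pi^C$ and $(\Pi^\vee)^C$ when the first vector lies in that part. Consequently
\begin{equation}\label{casselman}
e_C\in\Pi\otimes\Pi^\vee\quad\text{maps to}\quad e_{C_L}\in\Pi_N\otimes(\Pi^\vee)_{N^-}\subset\End(\Pi_N).
\end{equation}

On $N_0$-invariant forms, let $U\varphi=e_{N_0}(t*\varphi)$.

\begin{lem}\label{projector}
On $N_0$-invariant nearly holomorphic forms, $U$ is locally finite and $e_P=\lim U^{j!}$ exists. Its image consists of holomorphic forms. This image maps isomorphically onto the part of the Jacquet module where $t*$ has unit eigenvalues, and the resulting action of $L$ preserves $\|\cdot\|$.
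\end{lem}

\begin{proof}
The operator $U$ preserves weights, degrees and any level $N_0C_LC^-$, so it is locally finite. On holomorphic forms its eigenvalues are integral, by Proposition \ref{ST}. Let $\varphi$ be any generalized eigenvector, with eigenvalue $c$. Choose $Z_1,\dots,Z_j\in\Lie N^-(\C)$ such that $Z_1\cdots Z_j\varphi$ is non-zero and holomorphic. Its eigenvalue is $p^{-2j}c$, so $\val c\ge2j$. This proves the first two assertions, and the third follows from the facts just recalled.

An element $m\in L\cap\End(\Lambda^+)$ acts by $\varphi\mapsto e_{N_0}(m*\varphi)$, and $t^{-1}$ acts by $\lim U^{j!-1}$. Both have norm at most $1$, and together they generate $L$ as a monoid.
\end{proof}

Forms in the image of $e_P$ are called \emph{ordinary}. Let $\CV$ be the closure, among bounded functions on $\CY$, of the span of the avatars of ordinary cusp forms of discrete weights and tame level $K^p$.

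Everything above applies to $-V$, with base point $-J$. This replaces holomorphic forms by anti-holomorphic ones, and $P$, $t$, $\Omega$ by $P^-$, $t^{-1}$, $\Omega^{-1}$. The resulting objects are denoted $\CY^\flat$, $U^\flat$, $e_P^\flat$, $\CV^\flat$. We view $\CV\hat\otimes\CV^\flat$ as the closure of $\CV\otimes\CV^\flat$ among bounded functions on $\CY\times\CY^\flat$.

For each discrete $\kappa$, fix an orthogonal decomposition into irreducibles $\pi$ of the space generated by the holomorphic cusp forms of weight $\kappa$. Isomorphic summands are allowed. Let $\pi_p^\ord\subset(\pi_p)_N$ be the summand on which the eigenvalues of $t$ have valuation $-|\kappa|$. The ordinary forms of tame level $K^p$ in $\pi$ make up the space
\[M(\pi)=R_\kappa\otimes\pi_p^\ord\otimes(\pi^p_f)^{K^p}.\]
We say that $\pi$ is \emph{$P$-ordinary} if $M(\pi)\ne0$. Let $M^\flat(\pi)$ be the analogous space in $\bar\pi\cong\pi^\vee$. The Petersson pairing, with its factor at $p$ replaced by the pairing of Jacquet modules, puts $M(\pi)$ and $M^\flat(\pi)$ in duality.

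\section{The doubled group and restriction of forms}\label{doubled}

\subsection{Coordinates}
Let $W=V\oplus(-V)$ and $\bG=U(W)\supset G\times G$, with base point $(J,-J)$. Write $(v_1,v_2)=[x,y]$, where $x=(v_1+v_2)/2$ and $y=v_1-v_2$. Put $V^d=\{y=0\}$ and $V_d=\{x=0\}$. For $Z\in\g$ define elements of $\bG$ by
\[\bu(Z)[x,y]=[x+Zy,y],\qquad\bw[x,y]=[y,x].\]
Let $\bP=\mathbf M\bU$ be the stabilizer of $V^d$, where $\bU=\bu(\g)$ and $\mathbf M$ also stabilizes $V_d$. Let $\Delta$ be the determinant of $\bP$ on $V^d$.

The Hodge decomposition of $W$ is given by $W^\pm=V^\pm\oplus V^\mp=\{x=\pm\eps y/2\}$. Let $\bN$ and $\bN^-$ be the unipotent radicals of the stabilizers of $W^+$ and $W^-$. The element $\eta=\bw\,\bu(-\eps/2)\in\bG(\Q_p)$ carries $W^+$ to $V^d$. So $\bN$ consists of the elements $\bn(Z)=\eta^{-1}\bu(Z)\eta$, and
\[\bn(Z)(v,v)=\bigl(v+(Zv)^+,\,v-(Zv)^-\bigr).\]

For $m\in L$, let $Z_m\in\Lie L$ act on $V^+$ by $1-m$. The last formula shows that $\bn(Z_m)(m,1)$ lies in $\bP$, and acts on $V^d\cong V$ by $1$ on $V^+$ and by $m$ on $V^-$. If $g=um\bar u\in NLN^-$, then $(g^{-1},1)=(\bar u^{-1},\bar u^{-1})(m^{-1},1)(u^{-1},\bar u)$. Therefore
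\begin{equation}\label{bigcell}
(g^{-1},1)=\mathbf p\cdot\bn\bigl(Z_m-(u-1)-(\bar u-1)\bigr),\qquad\mathbf p\in\bP,\quad\overline{\Delta(\mathbf p)}=\det m.
\end{equation}
If $g\notin NLN^-$, then $(g,1)V^d$ meets $W^+$, so $(g^{-1},1)\notin\bP\bN$.

\subsection{$q$-expansions}
A \emph{cusp} is an element $g\in\bG(\A_f)$ with $g_pW^+=V^d$; equivalently, $g_p\in\mathbf M(\Q_p)\eta\bN$. Let $\gamma_g\in\bG(\C)$ be the element that agrees with $g_p$ on $W^+$ and carries $W^-$ to $V_d$. Multiplication by $J$ identifies $\g_\R$ with the hermitian matrices for the polarization. Let $Z=J\zeta$, with $\zeta$ in the hermitian upper half space; the base point is $\zeta=i/2$. A nearly holomorphic form $f$ on $\bG$, extended as in Section \ref{nearly}, has an expansion
\[f(\bu(Z)\gamma_g,g)=\sum_{\beta\in\g(\Q),\ \beta J\ge0}a_\beta(f,g)\,\be((\beta,Z)).\]
Classically, this is the Fourier expansion with $(\operatorname{Im}\zeta)^{-1}$ set equal to $0$.

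Define $\beta^g\in\g(\Q_p)$ by requiring $(\beta^g,Z)=(\beta,Z')$ whenever $g_p\bn(Z)g_p^{-1}=\bu(Z')$. A polynomial $D$ on $\g_\C$ acts on functions on $\bG$, the linear form $(\cdot,Z)$ acting as the right derivative along $\bn(Z)$. Since $\gamma_g$ and $g_p$ conjugate $\bN$ in the same way,
\begin{equation}\label{theta}
a_\beta(Df,g)=D(2\pi i\beta^g)\,a_\beta(f,g).
\end{equation}

\subsection{The $q$-expansion principle}
We use the following results of Katz \cite[\S\S1.9--1.12, Lemma 5.1.27]{Ka78}. The last one rests on Ribet's irreducibility theorem \cite{DR}; see \cite{DP} for the geometry at ramified primes. They hold for every $p$.

\begin{thm}[Katz]\label{katz}
A finite sum $f$ of nearly holomorphic Hilbert modular forms of level $\Gamma_{00}(Np^r)$, of any weights, defines a $p$-adic modular form through the unit root splitting. At the Tate object, this splitting amounts to setting $(\operatorname{Im}z)^{-1}=0$. At an ordinary CM point, it is the Hodge splitting. The value of $f$ at any ordinary point over $\CO$ with trivialized formal group is bounded by the supremum of its $q$-expansion coefficients at an unramified cusp.
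\end{thm}

For $f$ on $\bG$, let $\hat f$ be the avatar of $f|_{G\times G}$, a function on $\CY\times\CY^\flat$.

\begin{prop}\label{qexp}
For every nearly holomorphic $f$ on $\bG$ we have $\|\hat f(y,y')\|\le\sup_{\beta,g}\|a_\beta(f,g)\|$.
\end{prop}

\begin{proof}
The element $x=(y,y')$ stabilizes $W^+$, and $a_\beta(x*f,g)=a_\beta(f,gx)$. So we may assume $y=y'=1$.

Let $B\subset Y$ be the totally real subalgebra. Identify $V$ with $Y$, the form being $\tr_{Y/\K}(\delta v\bar v')$ with $\bar\delta=-\delta$. The isomorphism
\[Y\otimes_BY\to W,\qquad v\otimes c\mapsto(cv,c\bar v),\]
embeds $G_0=\mathrm{SL}_B(Y)$, acting on the first factor, in $\bG$. A norm one element $x\in Y$ maps to $(x,x^{-1})$. So $J$ and $\Omega$ map to $(J,-J)$ and $(\Omega,\Omega^{-1})$. The lines $V^\pm$, $B$ and $B\delta$ generate $W^\pm$, $V^d$ and $V_d$.

Thus $f_0=f|_{G_0}$ is a sum of nearly holomorphic Hilbert modular forms for $B$, and $\hat f(1)$ is its value at $A$ with its trivialized formal group. Rescale one basis vector of the lattice at each prime dividing the level, at $p$ using the vector in $V^+$. Then $f_0$ has level $\Gamma_{00}(Np^r)$. An unramified cusp is given by some $h\in G_0(\A_f)$ with $h_pV^+=B\otimes\Q_p$, and this is a cusp of $\bG$. The Tate object there is a quotient of a torus whose cocharacters span $B$. With our normalization of $\Lie\mathbb G_m$, its canonical frame is therefore $\bu(Z)\gamma_h$. Each $q$-expansion coefficient of $f_0$ is then a finite sum of coefficients $a_\beta(f,h)$. Apply Theorem \ref{katz} to each simple factor of $B$ in turn.
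\end{proof}

\section{Eisenstein series and zeta integrals}\label{zeta}

\subsection*{Plan of this section}
After fixing the data, we choose a section at each place and compute two things: its Fourier coefficient
\[W_\beta(f_v,g)=\int f_v(\bw\,\bu(Z)g)\,\psi_v(-(\beta,Z))\,dZ,\]
and its zeta integral. The additive measures are self-dual at $p$, and give volume $1$ to the completions of a fixed lattice at the other finite places.

\subsection{Critical data and the doubling method}\label{data}
Put $k_\s=\max(\ell_\bs,\,n-\ell_\s)$. We call $(\kappa,\chi)$ \emph{critical} if
\[\kappa_\s^{\min}\ge k_\s\quad\text{whenever }a_\s>0.\]
Then $\kappa$ is discrete. Define
\begin{equation}\label{Einfty}
h_{\s,j}=\kappa_{\s,j}+\ell_\s-a_\bs+1-j,\qquad E_\infty(\kappa,\chi)=\prod_\s\prod_{j=1}^{a_\s}\frac{\Gamma(h_{\s,j})}{(2\pi i)^{h_{\s,j}}}.
\end{equation}
The archimedean parameter of $\pi\times\chi|\cdot|^{(1-n)/2}$ is the sum of the characters $\s^{h}\bs^{h'}$ with $h=h_{\s,j}$ and $h+h'=\ell_\s+\ell_\bs+1-n$. Our condition says exactly that $h\ge1$ and $h'\le0$ throughout, which is Deligne's criticality. The point is to the left of the center when $\ell_\s+\ell_\bs<n$.

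Fix a critical pair and put
\[\alpha=\max(n,\ell_\s+\ell_\bs),\qquad b=\min(0,\ell_\s+\ell_\bs-n),\qquad\nu_{\s,j}=\kappa_{\s,j}-k_\s\ge0.\]
Then $k_\s=\alpha-\ell_\s=\ell_\bs-b$ and $k_\s+k_\bs+b=\alpha$. Moreover $b=0$ or $\alpha=n$.

A function on $H$ is \emph{locally algebraic of weight $\kappa$} if it is a sum of products $F=F^\sm F^\alg$, where $F^\sm$ is locally constant and $F^\alg$ is a matrix coefficient of $R_\kappa$. Fix such a product. We can write $F^\alg=D\cdot\prod_\s\det_\s^{k_\s}$, where $D$ is a matrix coefficient of $R_\nu$. It is a polynomial on $\End(V^+_\C)=\Lie L(\C)$, and we extend it to $\g_\C$ through the projection $\beta\mapsto\beta_0$ onto $\Lie L$.

Let $\chi_s=\chi|\cdot|_\K^s$. Let $I(\chi_s)$ be the space of smooth functions on $\bG(\A)$ with $f(\mathbf pg)=\chi_s(\overline{\Delta(\mathbf p)})f(g)$, and let $E_f$ be the Eisenstein series of $f$. The standard $L$-function is that of the base change of $\pi$, normalized so that at a split place $w$ we view $\pi_v$ as a representation of $\GL(V\otimes_\K\K_w)$.

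\begin{thm}[\cite{GPSR,Li}]\label{doubling}
Let $\pi$ be cuspidal, $\varphi\in\pi$ and $\operatorname{Re}s\gg0$. Then
\[\int_{G(\Q)\backslash G(\A)}\chi({\det}_Vg_2)E_f(g_1,g_2)\varphi(g_2)\,dg_2=(Z(f)\varphi)(g_1),\qquad Z(f)=\int_{G(\A)}f((g^{-1},1))\pi(g)\,dg.\]
If $v\notin S$, $v\nmid p\infty$, and $f_v$ is the spherical section with $f_v(1)=1$, then
\[d_v(\chi_s)Z_v(f_v)=L_v\bigl(s+\tfrac{1-n}2,\pi\times\chi\bigr)\,e_{K_v},\qquad d_v(\chi)=\prod_{j=0}^{n-1}L_v(-j,\chi|_{\K^+}\,\eta_{\K/\K^+}^j).\]
\end{thm}

\subsection{Local calculations at finite places $v\nmid p$}
Outside $S$ we take the spherical section. For $v\in S$, let $f_v$ be supported on $\bP\cdot(K_v\times1)$ and equal to $1$ on $K_v\times1$, and put $d_v=1$. Then $Z_v(f_v)=e_{K_v}$.

\begin{lem}\label{tame}
Let $\beta\in\g(\Q)$ be invertible and $g\in\bG(\A_f^p)$. For any finite set of characters $\chi$, there are finitely many $c_j\in\CO$ and id\`eles $x_j$ trivial at $p\infty$ such that, for all $\chi$ in the set,
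\[\prod_{v\nmid p\infty}d_v(\chi_s)W_\beta(f_v,g_v)=\sum_jc_j\,\chi_s(x_j).\]
\end{lem}

\begin{proof}
Let $v$ lie above the prime $l$. For $v\notin S$, the Iwasawa decomposition reduces $W_\beta$ to a Siegel series. By \cite[Theorem 13.6]{Sh97}, its product with $d_v$ is a polynomial over $\Z[1/l]$ in a value of $\chi_s$, and equals $1$ for almost all $v$. For $v\in S$, Karel's lemma \cite{Kar} says that $W_\beta$ equals the integral over any sufficiently large lattice. It is thus a finite sum of values of $\chi_s$ multiplied by roots of unity and by powers of $l$.
\end{proof}

\subsection{Local calculations at places dividing $p$}
Let $\Phi_0$ be the function on $\End(V^+)$ that equals $F^\sm(m)\chi_p(\det m)$ on $H$ and vanishes elsewhere. Let $\mathfrak m\subset\Lie N\oplus\Lie N^-$ be the annihilator of $(N_0-1)\oplus(N_0^--1)$. For $r\ge0$ put
\[\Phi_r(\beta)=\Phi_0(\beta_0)\,1_{p^r\mathfrak m}(\beta-\beta_0).\]
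We take $r$ so large that $\Phi_r$ is supported on invertible elements. Let $f_p$ be the section supported on $\bP\bN$ with
\[f_p(\bn(Z))=\int\Phi_r(\beta)\,\psi_p((\beta,Z))\,d\beta.\]
Since $\bw\eta\in\bU$, Fourier inversion gives
\begin{equation}\label{Wp}
W_\beta(f_p,\eta)=\Phi_r(\beta).
\end{equation}
Averaging $f_p$ over $N_{r'}\times N^-_{r'}$, for $r'\ge r$, replaces $r$ by $r'$. We use the Haar measure $dg=\delta_P(m)^{-1}du\,dm\,d\bar u$ on $NLN^-$, with $\vol H=1$.

\begin{prop}[The main calculation]\label{Zp}
Let $\operatorname{Re}s\gg0$. The image of $Z_p(f_p)\in\pi_p\otimes\pi_p^\vee$ in $(\pi_p)_N\otimes(\pi_p^\vee)_{N^-}$ is an endomorphism of $(\pi_p)_N$ that preserves every subrepresentation. On an irreducible subrepresentation $\tau\otimes\delta_P^{1/2}$, with $\tau=\otimes_w\tau_w$, it equals
\[\prod_{w\mid p}\gamma\bigl(s+\tfrac{1-n}2,\tau_w\otimes\chi_w,\psi_w\bigr)^{-1}\int_HF^\sm(h)\,\tau(h)^{-1}dh.\]
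\end{prop}

\begin{proof}
Put $\check\Phi_0(m)=\int\Phi_0(x)\psi_p(-\tr xm)\,dx$ and $\phi(m)=\check\Phi_0(m)\chi_s(\det m)\delta_P(m)^{-1}$. We have $\psi_p(\tr x)=1$ for $x\in H$, so \eqref{bigcell} gives
\[Z_p(f_p)=\int_L\phi(m)\,e_{N_r}\pi_p(m)\,e_{N_r^-}\,dm.\]
Let $C_L\subset H$ be a principal congruence subgroup under which $\phi$ is invariant. Choose open compact subgroups $C_1=N_rC_LC_1^-$ and $C_2=C_2^+C_LN_r^-$, with $C_1^-$ and $C_2^+$ so small that $Z_p(f_p)=e_{C_1}Z_p(f_p)e_{C_2}$. The support of $\check\Phi_0$ is bounded in $\End(V^+)$. We may therefore also assume that $m^{-1}C_1^-m\subset N_r^-$ whenever $\phi(m)\ne0$.

For $x\in\pi_p^{C_2}$, the vector $\pi_p(m)x$ is then fixed by $C_1^-$. Hence
\[Z_p(f_p)x=\int_L\phi(m)\,e_{N_r}e_{C_L}\pi_p(m)x\,dm,\]
and the integrand lies in the finite-dimensional space $\pi_p^{C_1}$. So we may project to the Jacquet module under the integral sign. Applying \eqref{casselman} to $C_2$, we find that the image of $Z_p(f_p)$ is $\int_L\phi(m)(\pi_p)_N(m)\,dm$.

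On $\tau\otimes\delta_P^{1/2}$ this is
\[\int_L\check\Phi_0(m)\,\chi_p(\det m)\prod_w|\det m_w|_w^{s-a_{\bar w}/2}\,\tau(m)\,dm.\]
Since $-a_{\bar w}/2=\frac{1-n}2+\frac{a_w-1}2$, this is a Godement--Jacquet integral at the point $s+\frac{1-n}2$. The Fourier transform of $\check\Phi_0$ is $\Phi_0$. By the functional equation \cite[Theorem 3.3]{GJ}, the integral equals $\prod_w\gamma^{-1}$ times $\int_H\Phi_0(h)\chi_p(\det h)^{-1}\tau(h)^{-1}dh$.
\end{proof}

\subsection{Local calculations at archimedean places}
Everything here factors over the real places, so we work at one place $\{\s,\bs\}$. For $\gamma\in\bG(\C)$, let $j_\s(\gamma)$ and $j'_\s(\gamma)$ be the determinants of
\[\gamma^{-1}:V^d_\s\to(W/W^-)_\s\qquad\text{and}\qquad\gamma^{-1}:V^d_\s\to(W/W^+)_\s,\]
normalized to be $1$ at $\gamma=1$. On real points $j'_\bs=\overline{j_\s}$ and $|j_\s|=|j_\bs|$. With $\Gamma_n(\alpha)=\prod_{j=0}^{n-1}\Gamma(\alpha-j)$, define sections of $I(\chi_s)$ by
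\[f^0=j_\s^{-k_\s}\,j_\bs^{-k_\bs}\,|j_\s|^{-2(b+s)},\qquad f_\s=\Gamma_n(\alpha)\,(2\pi i)^{-\deg D-n(\alpha-n)}\,Df^0.\]

\begin{lem}\label{Winfty}
For invertible $\beta$, the function $W_\beta(f^0,\cdot)$ is entire in $s$. At $s=0$ it vanishes unless $\beta J>0$. In that case it is killed by $\Lie\bN^-(\C)$, and up to a constant
\[W_\beta(f^0,\bu(Z)\gamma_\eta)=\Gamma_n(\alpha)^{-1}\,{\det}_\s(2\pi i\beta\eps)^{\alpha-n}\,\be(\tr_\s\beta Z).\]
\end{lem}

\begin{proof}
Write $Z=J\zeta$, $\zeta=\zeta_1+i\zeta_2$ and $T=\beta J=i\beta\eps$. The $W^+$-component of $(\bw\,\bu(Z)\gamma_\eta)^{-1}[v,0]$ has $y$-coordinate $-Zv$, while that of $[v,0]$ has $y$-coordinate $\eps v$. So $j_\s$ and $j_\bs$ both take the value $\det(-\eps Z)=\det(-i\zeta)$ at $\bw\,\bu(Z)\gamma_\eta$. If $g$ is real and lies over $\zeta$, then $|j_\s(\bw g)|^2=|\det\zeta|^2/\det(2\zeta_2)$. The function to be computed is therefore $\be(\tr T\zeta_1)\det(2\zeta_2)^{b+s}\,\xi(\alpha+s,b+s)$, where
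\[\xi(\alpha,b)=\int\det(\zeta_2-ix)^{-\alpha}\det(\zeta_2+ix)^{-b}\,\be(-\tr Tx)\,dx,\]
the integral being over hermitian matrices.

For invertible $T$, the function $\xi$ is entire on $\C^2$ \cite{Sh82}. Let $-b$ be a non-negative integer and $\operatorname{Re}\alpha\gg0$. Fourier inversion in the Gamma integral of the positive cone shows that $\xi=0$ unless $T>0$, and that for $T>0$ it is a constant times
\[(2\pi)^{n\alpha}\,\Gamma_n(\alpha)^{-1}\det\bigl(\zeta_2-\tfrac1{2\pi}\partial_T\bigr)^{-b}\bigl[\det(T)^{\alpha-n}e^{-2\pi\tr T\zeta_2}\bigr].\]
This persists for all $\alpha$. As $b=0$ or $\alpha=n$, the differential operator acts as multiplication by $\det(2\zeta_2)^{-b}$. The formula follows, and it is holomorphic in $Z$.
\end{proof}

\begin{prop}\label{Zinfty}
Let $\pi_\infty$ be the holomorphic discrete series of weight $\kappa$, and $f_\infty=\otimes f_\s$. The compression of $Z_\infty(f_\infty)$ to the lowest $K_\infty$-type is holomorphic for $\operatorname{Re}s>-1$. At $s=0$ it is a constant times
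\[E_\infty(\kappa,\chi)\int_{K_\infty}F^\alg(k)\,R_\kappa(k)^{-1}dk.\]
\end{prop}

\begin{proof}
\emph{Reduction to $b=0$.} Write $g=u\,m(g)\,\bar u$ in $N(\C)L(\C)N^-(\C)$. The compression of $\pi_\infty(g)$ is $R_\kappa(m(g))$. The element $m(g)$ is a contraction of $V^+_\C$, and $\det_\s m(g)=j'_\bs((g^{-1},1))^{-1}$.

Right translation by $\bn(Z)$ fixes $j'_\bs$. It multiplies both $j_\s$ and $j_\bs$ by $\det_\s(1-\omega Z)$, where $\omega$ is a matrix-valued function on the compact space $\bP(\R)\backslash\bG(\R)$, with $\omega(1)=\eps$. Hence $Df^0=D_{\alpha+s}(\omega)f^0$, where $D_x(\omega)$ is the result of applying $D$ to $\det(1-\omega Z)^{-x}$ at $Z=0$. The compressed integrand is thus
\[D_{\alpha+s}(\omega)\,|j_\s|^{-2(\alpha+s)}\,R_\nu(m(g)),\]
with $\omega$ and $j_\s$ evaluated at $(g^{-1},1)$. The outer factors are bounded, and $|j_\s|^{-2x}$ is integrable for $x>n-1$. This proves holomorphy. It also shows that both sides of the asserted identity depend only on $D$ and $\alpha$, because $h_{\s,j}=\nu_{\s,j}+\alpha-a_\bs+1-j$. So we may assume $b=s=0$.

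\emph{The Fock model.} Write $a,\nu$ for $a_\s,\nu_\s$ and $a',\nu'$ for $a_\bs,\nu_\bs$. The section $f^0$ is now a scalar lowest weight vector. Since $\alpha\ge n$, the substitution $\beta=x\,{}^ty\,\eps$, with $x,y\in M_{n,\alpha}$, identifies the corresponding generalized Verma module with the $\GL_\alpha$-invariants in the Fock model $\C[x,y]$ \cite{KV}. Split $x$ and $y$ into blocks $x_1,y_1$ with $a$ rows and $x_2,y_2$ with $a'$ rows. Then $\Lie(N\times N^-)$ acts by the entries of $x_1{}^ty_2$ and $x_2{}^ty_1$, and $\Lie(N^-\times N)$ by the corresponding Laplacians. Because $f^0(\bn(Z))=\det(1-\eps Z)^{-\alpha}$, evaluation of a section at $1$ is the Gaussian mean over $y=\bar x$.

Our polynomial becomes $D(x_1{}^ty_1,\,y_2{}^tx_2)$. By the Gamma integral, its mean is $(\alpha)_\nu(\alpha)_{\nu'}D(1)$, where $(\alpha)_\nu=\prod_i\Gamma(\nu_i+\alpha+1-i)/\Gamma(\alpha+1-i)$. Let $\mathrm S_\nu$ be the representation of $\GL_\alpha$ with highest weight $\nu$. In $\C[x_1,y_2]\otimes\C[y_1,x_2]$, the $\GL_\alpha$-factor of our polynomial is the identity endomorphism of $\mathrm S_\nu\otimes\mathrm S_{\nu'}^\vee$. By \cite{KV}, its harmonic projection $D_0$ replaces this identity by the projector onto the Cartan component $\mathrm S_{\nu,\nu'}$. The mean is invariant under separate unitary actions on $x_1$ and $x_2$, so on this factor it is a multiple of the trace. Hence
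\[(D_0f^0)(1)=\theta\,D(1),\qquad\theta=(\alpha)_\nu(\alpha)_{\nu'}\,\frac{\dim\mathrm S_{\nu,\nu'}}{\dim\mathrm S_\nu\,\dim\mathrm S_{\nu'}}.\]

\emph{Schur orthogonality.} All sections in this module are square integrable on $G(\R)$, so the zeta integral is $\g\times\g$-equivariant on it. The difference $(D-D_0)f^0$ lies in the image of the raising operators $\Lie(N\times N^-)$, and contributes nothing to the compression. The section $D_0f^0$ is killed by the lowering operators. By $K_\infty\times K_\infty$-equivariance,
\[(D_0f^0)((g^{-1},1))=\theta\,F^\alg(m(g^{-1})),\]
which is a matrix coefficient of $\pi_\infty(g^{-1})$. So the compressed zeta integral of $Df^0$ is
\[\theta\,\frac{\dim R_\kappa}{\deg\pi_\infty}\int_{K_\infty}F^\alg(k)R_\kappa(k)^{-1}dk.\]
Put $d_{ij}=\alpha+1-i-j$ for $i\le a$, $j\le a'$. The formulas of Harish-Chandra and Weyl give, the first up to a constant,
\[\frac{\deg\pi_\infty}{\dim R_\kappa}=\prod_{i,j}(\nu_i+\nu'_j+d_{ij}),\qquad\frac{\dim\mathrm S_{\nu,\nu'}}{\dim\mathrm S_\nu\dim\mathrm S_{\nu'}}=\prod_{i,j}\frac{(\nu_i+\nu_j'+d_{ij})\,d_{ij}}{(\nu_i+d_{ij})(\nu_j'+d_{ij})}.\]
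The scalar in front of the integral is therefore a constant times
\[\Gamma_n(\alpha)^{-1}\prod_{i\le a}\Gamma(\nu_i+\alpha-a'+1-i)\prod_{j\le a'}\Gamma(\nu'_j+\alpha-a+1-j).\]
The arguments are the $h_{\s,i}$ and $h_{\bs,j}$. Their sum differs from $\deg D+n(\alpha-n)$ by an integer depending only on the signature. The definition of $f_\s$ now gives the result.
\end{proof}

\subsection{The global Eisenstein series}
Let $f$ be the product of the sections chosen above. Put $\Nm(\beta)=\prod_{\{\s,\bs\}}\det_\s(\beta\eps)$; on $\Lie L$ this is $\prod_\s\det_\s\beta_0$. Define
\[\Psi_r(\beta)=\Phi_r(\beta)\,D(\beta_0)\,\Nm(\beta)^{\alpha-n}.\]
Since $\alpha-k_\s=\ell_\s$, we have
\begin{equation}\label{Psi}
\Psi_r(\beta_0)=F(\beta_0)\,\hat\chi(\det\beta_0)\,\Nm(\beta_0)^{-n}\qquad(\beta_0\in H).
\end{equation}
This identity has the same form on both sides of the center.

\begin{prop}\label{coefficients}
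The series $\prod_{v\nmid p\infty}d_v(\chi_s)\cdot E_f$ is regular at $s=0$, and its value there is nearly holomorphic. A suitable constant multiple $E_r(F,\chi)$ of this value has the following properties at every cusp $g$. The $\beta$-th Fourier coefficient of $E_r(F,\chi)$ vanishes on $\bG(\R)g$ unless $\beta J>0$, and then
\[a_\beta(E_r(F,\chi),g)=\hat\chi(c_{\beta,g})\,\Psi_r(\beta^g).\]
Here $c_{\beta,g}\in\CO[X]$ is independent of $r$ and $F$, and can be taken the same for any finite set of $\chi$.
\end{prop}

\begin{proof}
Let $\operatorname{Re}s\gg0$. At a cusp, the support of $f_p$ kills all terms of $E_f$ outside the big cell. So the $\beta$-th Fourier coefficient is a constant times $\prod_vW_\beta(f_v,g_v)$.

Suppose first that $g_p=\eta$. By \eqref{Wp}, only invertible $\beta$ occur. Lemmas \ref{tame} and \ref{Winfty} show that the normalized coefficients are entire, and with \eqref{theta} they give the stated formula at $s=0$.

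In general $g_p\in\mathbf m\eta\bN$ and $\gamma_g=\mathbf m\gamma_\eta$, with $\mathbf m\in\mathbf M(\Q_p)$. The factor in $\bN$ contributes a root of unity. At any place, left translation by $\mathbf m$ transforms $\beta$ and multiplies $W_\beta$ by $(\chi^{-1}|\cdot|_\K^n)(\Delta\mathbf m)$. At infinity this identity is algebraic in $\mathbf m$, so it extends from $\mathbf M(\R)$ to $\mathbf M(\C)$. The factors at $p$ and $\infty$ thus multiply to $\hat\chi(\Delta\mathbf m)^{-1}$ times a unit, which we absorb in $c_{\beta,g}$.

By weak approximation, an automorphic form that vanishes on $\bG(\R)g$ for all cusps $g$ is zero. Apply this to the leading term at a putative pole, and to the derivatives along $\Lie\bN^-(\C)$ of the series with $D=1$. We find that there is no pole and that this series is holomorphic. Its image under $D$ is then nearly holomorphic.
\end{proof}

\begin{lem}\label{constantterm}
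Let $I\subset W$ be a rational isotropic line, and let $Z_I$ be the center of the unipotent radical of its stabilizer. The constant term of $E_r(F,\chi)$ along $Z_I$ vanishes at every $g\in\bG(\A)$ with $I\subset g_pW^+$.
\end{lem}

\begin{proof}
Rational Lagrangians containing $I$ are dense among the $p$-adic ones. After moving $g_p$ within its coset for the level, and translating by $\bG(\Q)$, we may assume $g_pW^+=V^d$. Then $Z_I\subset\bU$, and every $\beta$ with $\beta J>0$ defines a non-trivial character of $Z_I$.
\end{proof}

\part*{Part II: Panchishkin families and $p$-adic $L$-functions}

\section{Local theory of $P$-ordinary forms}\label{local}

\subsection{A slope inequality}
Fix a discrete weight $\kappa$. Write the space of all holomorphic forms of weight $\kappa$ and tame level $K^p$ as $R_\kappa\otimes\CH$. Then $\CH$ is an admissible representation of $G(\Q_p)$. By Lemma \ref{projector}, $R_\kappa\otimes\CH^\ord$ has an $L$-invariant norm.

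Let $I=I^+\oplus I^-$, with $I^\pm\subset V^\pm$, be an isotropic $\K$-stable subspace, and put $r_\s=\dim I^-_\s$. Let $z\in L$ act by $1$ on $V^+\cap(I^-)^\perp$ and by $p^{-1}$ on a $\K$-stable complement in $V^+$. Then $z$ acts by $p$ on $I^-$, and trivially on $I^+$ and on $I^\perp/I$. Let $N_z\subset L$ be the unipotent group contracted by $z$. It lies in the unipotent radical of the stabilizer of $I$. Write $\kappa_\s(r)$ for the sum of the last $r$ entries of $\kappa_\s$.

\begin{lem}\label{slope}
Let $M$ be a subquotient of $\CH^\ord$. Every eigenvalue $c$ of $z$ on $M_{N_z}$ satisfies
\[\val c\ge\sum_\s\bigl(\kappa_\bs(r_\s)-r_\s(a_\bs-r_\s)\bigr).\]
\end{lem}

\begin{proof}
By exactness we may take $M=\CH^\ord$. Let $C\subset N_z$ be open and compact. By \cite[\S4]{Cas}, $e_Cz$ has an eigenvector in $M^C$ with eigenvalue $c$. Tensor it with an $N_z$-invariant vector of $R_\kappa$, on which $z$ acts by $p^{-\sum\kappa_\bs(r_\s)}$. The result is an eigenvector of $\sum_{u\in C/zCz^{-1}}uz$, an operator of norm at most $1$. The sum has $p^{\sum r_\s(a_\bs-r_\s)}$ terms, and the inequality follows.
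\end{proof}

\begin{lem}\label{geometric}
Let $Q$ be the stabilizer of an isotropic $\K$-stable subspace $I_0\subset V\otimes\Q_p$, and $\Theta$ a smooth representation of its Levi quotient. Let $M\ne0$ be a subrepresentation of $(\Ind_Q^G\Theta)_N$ consisting of classes of functions that vanish on $\{g:I_0\subset gV^+\}$. Then $I_0$ has a conjugate $I=I^+\oplus I^-$ with $I^-\ne0$ for which, after transporting $Q$ and $\Theta$, there is a non-zero map $\lambda:M_{N_z}\to\Theta_{N\cap Q}$ satisfying
\[\lambda(mx)=\bigl|\det(m\mid\Lie N/\Lie(N\cap Q))\bigr|_p\,\Theta(m)\lambda(x)\qquad(m\in L\cap Q).\]
\end{lem}

\begin{proof}
This is the geometric lemma \cite{BZ}, for unnormalized induction. Every $P$-orbit of conjugates of $I_0$ contains one of the form $I^+\oplus I^-$. Filter the induced representation by open unions of orbits. Then $M$ maps non-trivially to the graded piece of some orbit with $I^-\ne0$. Take for $\lambda$ the integral over $(N\cap Q)\backslash N$.
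\end{proof}

\subsection{Irreducibility}

\begin{prop}\label{irreducible}
If $\pi$ is $P$-ordinary, then $\pi_p^\ord$ is irreducible.
\end{prop}

\begin{proof}
It has finite length. Let $\Theta$ be an irreducible quotient and $M$ the kernel. By Frobenius reciprocity $\pi_p\subset\Ind_P^G\Theta$, and $M$ consists of classes of functions vanishing on $P$. Suppose $M\ne0$, and apply Lemma \ref{geometric} with $I_0=V^+$.

As $I$ is conjugate to $V^+$, we have $r_\s=r_\bs$, and $tz^2$ acts on $I$ by $p$. So $tz^2$ acts on $\Theta$ by a scalar of valuation $-|\kappa|$. It acts by $p^{-2}$ on $\Lie N/\Lie(N\cap Q)$, which has dimension $\frac12\sum r_\s^2$. The eigenvalues of $t$ on $M$ also have valuation $-|\kappa|$. Hence $z$ has an eigenvalue $c$ on $M_{N_z}$ with $\val c=\frac12\sum r_\s^2$.

On the other hand, grouping $\s$ with $\bs$ in Lemma \ref{slope} and using \eqref{discrete} gives $\val c\ge\sum r_\s^2$. This contradicts $I^-\ne0$.
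\end{proof}

We define the representations $\tau_w$ in \eqref{Lvalue} by $\pi_p^\ord=(\otimes_w\tau_w)\otimes\delta_P^{1/2}$.

\subsection{Cuspidality}
Suppose $V$ contains a rational isotropic line $I_0$; otherwise all forms are cuspidal. Let $\varphi_0$ be the constant term of $\varphi$ along the stabilizer $Q$ of $I_0$.

\begin{prop}\label{cuspidal}
Let $\varphi$ be an ordinary holomorphic form of discrete weight $\kappa$. If $\varphi_0(g)=0$ whenever $I_0\subset g_pV^+$, then $\varphi$ is cuspidal.
\end{prop}

\begin{proof}
A holomorphic form is cuspidal when Siegel's operator kills it, that is, when $\varphi_0=0$. We first recall how $\GL(I_0)$ acts on constant terms. Choose $\gamma\in G(\R)P^-(\C)$ with $\gamma^{-1}I_0\subset V^+_\C$. The function $m\mapsto\varphi_0(\gamma m,g_f)$ on $L(\C)$ is a matrix coefficient of $R_\kappa$, left invariant under the unipotent radical of the stabilizer of $\gamma^{-1}I_0$. So $\GL(I_0)(\R)$ acts on the left by $\prod_\s\s^{\kappa_\s^{\min}}$. The constant term therefore maps $\CH$ to a representation $\Ind_Q^G\Theta$, where $\GL(I_0)(\Q_p)$ acts on $\Theta$ through $p$-components of Hecke characters of this infinity type.

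Suppose $\varphi_0\ne0$. Since $U$ is invertible on ordinary forms, the class of $\varphi_0$ in the Jacquet module is non-zero. Apply Lemma \ref{geometric} to the representation $M$ generated by its components. Here $r_\s\in\{0,1\}$. The eigenvalues of $z$ on $\Theta$ have valuation $-\sum r_\s\kappa_\s^{\min}$, because avatars of Hecke characters take unit values. The eigenvalues of $z$ on $\Lie N$ are non-positive powers of $p$, with product $p^{-\sum r_\s a_\s}$. So $z$ has an eigenvalue $c$ on $M_{N_z}$ with
\[\val c\le\sum_\s r_\s(a_\s-\kappa_\s^{\min}).\]
Lemma \ref{slope} gives $\val c\ge\sum r_\s(\kappa_\bs^{\min}-a_\bs+1)$. Hence $\sum r_\s(\kappa_\s^{\min}+\kappa_\bs^{\min}-n+1)\le0$, contradicting \eqref{discrete}.
\end{proof}

\section{Construction of $p$-adic $L$-functions}\label{construction}

\subsection{Statement of the main theorem}
Let $F=F^\sm F^\alg$ have weight $\kappa$, and let $\pi$ be $P$-ordinary of weight $\kappa$. The operator
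\[F^\sharp=\int_{K_\infty}F^\alg(k)R_\kappa(k)^{-1}dk\ \otimes\int_HF^\sm(h)\,\pi_p^\ord(h)^{-1}dh\]
on $M(\pi)$ has finite rank, and we extend the definition linearly in $F$. By the duality of Section \ref{ordforms}, $F^\sharp$ is an element of $M(\pi)\otimes M^\flat(\pi)$. Let $F^\sharp_\pi\in\CV\otimes\CV^\flat$ be its avatar. For given $F$, it is non-zero for only finitely many $\pi$.

In the definition \eqref{Lvalue} of $\CL(\pi,\chi)$, the product of the last two factors is understood as the value of a single meromorphic function. Its regularity at critical points is part of the theorem.

\begin{mainthm}\label{main}
Let $p$ be any prime satisfying Hypothesis \ref{ordhyp}, and let $K^p$ be any tame level. There is a unique continuous linear map
\[\mu:C(H\times X,\C_p)\to\CV\hat\otimes\CV^\flat\]
such that, for every critical pair $(\kappa,\chi)$ and every locally algebraic $F$ of weight $\kappa$,
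\[\mu(F\otimes\hat\chi)=c\sum_\pi\CL(\pi,\chi)\,F^\sharp_\pi.\]
The sum is over the $P$-ordinary $\pi$ of weight $\kappa$, and $c$ is a constant. Moreover:
\begin{enumerate}
\item $\mu$ is integral, that is, $\|\mu\|\le1$;
\item $(h_1\otimes h_2)\,\mu(F\otimes\phi)=\mu(F(h_2^{-1}\cdot h_1)\otimes\phi)$ for $h_1,h_2\in H$;
\item $(T\otimes1)\mu=(1\otimes T^\flat)\mu$ if $T$ is a Hecke operator of level $K^p$ away from $p$ or a central element of $L$, where $T^\flat$ is the image of $T$ under $g\mapsto g^{-1}$.
\end{enumerate}
\end{mainthm}

\begin{proof}
For a product $F$ and a critical $\chi$, put
\[\CG_r(F,\chi)(g_1,g_2)=\chi({\det}_Vg_2)\,E_r(F,\chi)(g_1,g_2),\qquad\CG(F,\chi)=(e_P\otimes e_P^\flat)\,\CG_r(F,\chi).\]
The form $\CG_r$ is nearly holomorphic in $g_1$ and nearly anti-holomorphic in $g_2$. It is invariant under $K^pN_0\times K^pN_0^-$, and has type $R_\kappa\otimes R_\kappa^\vee$ under $K_\infty\times K_\infty$.

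\emph{Step 1: the spectral expansion.} By Lemma \ref{projector}, $\CG$ is holomorphic in $g_1$ and anti-holomorphic in $g_2$. The vanishing in Lemma \ref{constantterm} is preserved by $U$ and $U^\flat$. So Proposition \ref{cuspidal}, applied to $V$ and to $-V$, shows that $\CG$ is cuspidal in both variables. It is therefore the sum of its orthogonal projections to the spaces $\pi\otimes\bar\pi'$, and these projections commute with $e_P\otimes e_P^\flat$.

By Theorem \ref{doubling} and analytic continuation, the projection of $\CG_r$ is zero for $\pi\ne\pi'$. For $\pi=\pi'$ it is a constant times the value of $\prod_vd_v(\chi_s)\,Z(f)$ at $s=0$. Its ordinary projection can be computed in the Jacquet modules. Propositions \ref{Zp}, \ref{irreducible} and \ref{Zinfty} now give
\begin{equation}\label{spectral}
\Omega^\chi\,\widehat{\CG(F,\chi)}=c\sum_\pi\CL(\pi,\chi)F_\pi^\sharp.
\end{equation}
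Since the Eisenstein series is regular at $s=0$ and $F^\sharp_\pi\neq0$ for suitable $F$, this also shows that $\CL(\pi,\chi)$ is finite.

\emph{Step 2: the congruences.} Take finitely many critical pairs $(F_i,\chi_i)$, of any weights, and let $\Xi=\sum_iF_i\otimes\hat\chi_i$. We claim that
\begin{equation}\label{kummer}
\Bigl\|\sum_i\Omega^{\chi_i}\,\widehat{\CG(F_i,\chi_i)}\Bigr\|\le\|\Xi\|.
\end{equation}
For $x\in X$, let $E^x_r=\sum_i\hat\chi_i(x)E_r(F_i,\chi_i)$. On the support of $\Phi_r$ we have $\beta-\beta_0\in p^r\mathfrak m$. So there is a real number $B$, depending only on the pairs, such that $\|\Psi_r(\beta)-\Psi_r(\beta_0)\|\le Bp^{-r}$ there for every $i$. By Proposition \ref{coefficients} and \eqref{Psi}, each $a_\beta(E^x_r,g)$ is thus within $Bp^{-r}$ of an $\CO$-linear combination of values of $\Xi$. Proposition \ref{qexp} gives
\[\|\hat E_r^x(y,y')\|\le\max(\|\Xi\|,Bp^{-r}).\]
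From the definition of avatars,
\[\Omega^\chi\,\widehat{\CG_r(F,\chi)}(y,y')=\hat\chi({\det}_Vy')\,\widehat{E_r(F,\chi)}(y,y').\]
Taking $x=\det_Vy'$, we obtain the same bound for $\sum_i\Omega^{\chi_i}\widehat{\CG_r(F_i,\chi_i)}$. Finally, for $2j\ge r$,
\[(U\otimes U^\flat)^j\,\CG_r=(t^j,t^{-j})*\CG_{2j},\]
and the action $*$ preserves the supremum norm. Letting $j$ run through the factorials proves \eqref{kummer}.

\emph{Step 3: conclusion.} By \eqref{kummer}, the right side of \eqref{spectral} defines a linear map of norm at most $1$ on the span of the critical functions $F\otimes\hat\chi$. This span is dense: take all $\kappa_{\s,j}=n$, any $F^\sm$, and $\chi=|\cdot|_\K^n$ times any character of finite order. Existence, uniqueness and (1) follow. Properties (2) and (3) hold for each $F^\sharp_\pi$, and so hold in general by continuity.
\end{proof}

\subsection{Specializations}

\begin{cor}[A single representation]\label{single}
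For every $P$-ordinary $\pi$ there is a unique bounded measure $\mu_\pi$ on $X$ with $\int\hat\chi\,d\mu_\pi=\CL(\pi,\chi)$ for all critical $\chi$.
\end{cor}

\begin{proof}
By \eqref{discrete} there is a critical infinity type with $\ell_\s+\ell_\bs=n$. It occurs for a character of $p$-power conductor, whose twists of finite order span a dense subspace of $C(X,\C_p)$. This gives uniqueness. Choose $F$ with $F_\pi^\sharp\ne0$. The measure $\mu(F\otimes\cdot)$ takes values in the finite-dimensional space with basis the non-zero $F^\sharp_{\pi'}$. Take its coordinate along $cF^\sharp_\pi$.
\end{proof}

Suppose next that $G(\R)$ is compact and $K^p$ is neat. Then $L=G(\Q_p)$, and every $\pi$ of tame level $K^p$ is $P$-ordinary. With $Y=\K^n$ the period $\Omega$ is central; let $\Omega^\kappa$ be the scalar by which it acts on $R_\kappa$. Avatars are left $G(\Q)$-invariant, and both $\CV$ and $\CV^\flat$ equal the completed cohomology
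\[\widetilde H^0=C\bigl(G(\Q)\backslash G(\A_f)/K^p,\C_p\bigr).\]

\begin{cor}[Completed cohomology]\label{definite}
There is a unique bounded measure $\CL_p$ on $X$, with values in the continuous endomorphisms of $\widetilde H^0$, such that $\int\hat\chi\,d\CL_p$ acts on $M(\pi)=R_\kappa\otimes\pi_f^{K^p}$ by the scalar $\Omega^{2\kappa}\CL(\pi,\chi)$, for every $\pi$ and every $\chi$ critical for $\pi$. Its values act by scalars on every $M(\pi)$, and they commute with $G(\Q_p)$ and with all Hecke operators.
\end{cor}

\begin{proof}
The group $H$ acts freely on the double quotient, with finitely many orbits. Define $\mathbb D(F)(y,y')=F(h)$ if $y=y'h$ with $h\in H$, and $0$ if there is no such $h$. The bounded maps $C(H,\C_p)\to\widetilde H^0\hat\otimes\widetilde H^0$ with the equivariance (2) are exactly the maps $(A\otimes1)\mathbb D$, with $A$ a bounded $H$-equivariant endomorphism of the same norm. Indeed, both are given by matrices of measures on $H$. So $\mu$ corresponds to an endomorphism-valued measure on $X$.

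For locally algebraic $F$ of weight $\kappa$, the function $\mathbb D(F)$ is the kernel of $F^\sharp$. It is thus a constant times $\Omega^{-2\kappa}\sum_\pi F_\pi^\sharp$, the factor $\Omega^{-2\kappa}$ removing the periods from the two avatars. Comparison with Main Theorem \ref{main} gives the interpolation property, after rescaling by a constant. The other assertions follow from the density of the critical $\chi$ for each $\pi$, and of $\bigoplus_\pi M(\pi)$ in $\widetilde H^0$.
\end{proof}

We return to arbitrary signature. Let $T_0\subset H$ be the diagonal torus, and $N_H^\pm$ the upper and lower unipotent subgroups. Let $e_B$ and $e_B^\flat$ be Hida's ordinary projectors for the group $L$, on $N_H^+$-invariant and $N_H^-$-invariant forms respectively. They have norm at most $1$ by Lemma \ref{projector}. The closures $\CV_B\subset\CV$ and $\CV_B^\flat\subset\CV^\flat$ of their images are the spaces of nearly ordinary forms. Let $\mathbf T$ be the $\Z_p[[T_0]]$-algebra generated on $\CV_B$ by the unramified Hecke operators and the diagonal torus of $L$. The role of the test vectors of \cite{EHLS} is played by linear forms $\xi$ on $\CV_B$ and $\xi^\flat$ on $\CV_B^\flat$, of norm at most $1$.

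\begin{cor}[Hida families]\label{hida}
There is a $\Z_p[[T_0]]$-linear map $\CL_{\xi,\xi^\flat}:\mathbf T\to\Meas(T_0\times X,\CO)$ with the following property. If $\omega=\kappa\,\omega_0$ with $\omega_0$ of finite order, and $(\kappa,\chi)$ is critical, then for $T\in\mathbf T$
\[\int\omega\otimes\hat\chi\ d\CL_{\xi,\xi^\flat}(T)=\frac{c'}{\dim R_\kappa}\sum_\pi\CL(\pi,\chi)\sum_i\xi(T\hat\varphi_i)\,\xi^\flat(\hat\varphi_i^\flat).\]
Here $c'$ is a constant, $(\varphi_i)$ is a basis of the nearly ordinary forms of character $\omega$ in $\pi$, and $(\varphi_i^\flat)$ is the dual basis for the pairing of Jacquet modules.
\end{cor}

\begin{proof}
For a continuous function $\omega$ on $T_0$, let $F_\omega(u^-xu^+)=\omega(x)$ on the open and closed subset $N_H^-T_0N_H^+$ of $H$, and let $F_\omega=0$ elsewhere. Define $\CL_{\xi,\xi^\flat}(T)$ by
\[\omega\otimes\phi\mapsto(\xi\,Te_B\otimes\xi^\flat e_B^\flat)\,\mu(F_\omega\otimes\phi).\]
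If $\omega=\kappa\omega_0$, then $F_\omega$ is locally algebraic, with $F^\alg$ the highest weight matrix coefficient of $R_\kappa$. The first factor of $F^\sharp_\omega$ is $(\dim R_\kappa)^{-1}$ times the projector onto the highest weight line. The second is a constant times $e_{N_H^+}e_{\omega_0}e_{N_H^-}$, where $e_{\omega_0}$ is the projector for the character $\omega_0$. Its image in the Jacquet modules for the Borel subgroups of $L$ is $e_{\omega_0}$, by the argument of Proposition \ref{Zp}. The formula follows.
\end{proof}

\subsection{Comments on the main theorem}

\begin{rmk}[The Gorenstein hypothesis]
Corollary \ref{hida} places the $L$-function in the dualizing module of $\mathbf T$. Suppose a local factor $\mathbb T$ of $\mathbf T$ is finite free over its weight algebra and Gorenstein, and let $\theta$ generate its dual. Then $\CL_{\xi,\xi^\flat}(T)=\theta(TL_p)$ for a unique $L_p\in\mathbb T\otimes_{\Z_p[[T_0]]}\Meas(T_0\times X,\CO)$. Let $\lambda$ be a classical point at which $\mathbb T$ is \'etale over the weight algebra, with idempotent $e_\lambda$ in the fiber. All $\pi$ belonging to $\lambda$ have the same $\CL(\pi,\chi)$, since $\gamma$-factors depend only on cuspidal support. Taking $T=e_\lambda$ shows that the value of $L_p$ at $(\lambda,\chi)$ is
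\[\theta(e_\lambda)^{-1}\cdot\CL(\pi,\chi)\cdot\frac{c'}{\dim R_\kappa}\sum_i\xi(\hat\varphi_i)\xi^\flat(\hat\varphi_i^\flat),\]
the sum now being over a basis of the $\lambda$-eigenspace. The first factor generates the congruence ideal. This is the shape of \cite[Main Theorem 9.2.2]{EHLS}, obtained without freeness of the module of forms, minimality or multiplicity one.
\end{rmk}

\begin{rmk}[Descent to the Hecke algebra]\label{descent}
In the definite case, the values of $\CL_p$ lie in the commutative algebra of bounded operators on $\widetilde H^0$ that are scalar on every $M(\pi)$. This algebra contains the big Hecke algebra, and may be regarded as its saturation. Thus a congruence between eigenforms, of any weights, slopes and types at $p$, implies a congruence between their $p$-adic $L$-functions. To place $\CL_p$ in the Hecke algebra itself, one would need the same conclusion from a congruence between eigenvalues alone. For $\GL_2$ this is supplied by the duality between forms and Hecke operators \cite{Lo}. We have not found a substitute for general $n$.
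\end{rmk}

\end{document}
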